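\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}[1]{\F\langle #1\rangle}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}

\title{A Bivariate Higman Embedding Theorem for Skew Fields\\ and Related Results}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
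  We study presentations of \emph{skew fields} by generators and relations.
  Following Cohn, a relation asserts that a square matrix of noncommutative
  polynomials is singular. Higman's embedding theorem says that a finitely
  generated group embeds in a finitely presented group iff it is recursively
  presented. We prove its analogue for skew fields. Over any finitely generated
  ground field $\F$, of any characteristic, our results are as follows.
  \begin{enumerate}
  \item A finitely generated skew field embeds in a finitely presented skew
    field iff it is recursively presented. The larger skew field can be taken
    to be the universal field of fractions of a domain
    $\fa{x,y}/(f_1,\ldots,f_m)$ on \emph{two} generators.
  \item A finitely generated skew field has solvable word problem iff it embeds
    in every existentially closed skew field. The ``if'' direction is a theorem
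    of Macintyre, and we supply the converse.
  \end{enumerate}
  The proofs use the idea behind Cohn's embedding theorem and the multivariate
  to bivariate reduction of Arvind and Joglekar: iterated commutators can stand
  in for infinitely many variables without changing the rank of any matrix.
\end{abstract}

\section{Introduction}

This paper is about two embedding problems for skew fields. The first is to
determine which skew fields are contained in \emph{finitely presented} ones. The
second is to characterize, in algebraic terms, the skew fields with
\emph{solvable word problem}.

For groups, both problems have classical answers. Higman \cite{Hig61} proved that
a finitely generated group embeds in a finitely presented group iff it has a
recursively enumerable (r.e.) set of defining relations. Neumann \cite{Ne73} and
Macintyre \cite{Ma72} proved that it has solvable word problem iff it embeds in
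every existentially closed group, and Boone and Higman \cite{BH74} gave a related
characterization. Higman's theorem was carried over to semigroups by Murskii
\cite{Mu67} and to associative rings by Belyaev \cite{Be78}. See \cite{KS95} for
other varieties, and \cite{Bel96} for the connection with existentially closed
algebras.

\paragraph{Combinatorial theory of skew fields}
The counterpart of the free group is the free skew field. Its word problem is
rational identity testing, which reduces to computing noncommutative rank. This
problem is in polynomial time \cite{GGOW20,IQS18}, and for formulas over
$\mathbb{Q}$ there are now even polynomial-size hitting sets \cite{OAI26}. For
recent work on subfields of free skew fields, see \cite{DV25}.

Presentations of general skew fields were studied from the 1970s on by Cohn
\cite[Chapters 5 and 6]{Co95} and Macintyre. They obtained analogues of
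amalgamated products, of the two-generator embedding theorem, of the
unsolvability of the word problem \cite{Ma73}, and of Britton's lemma and the
Adian--Rabin theorem \cite{Ma79}. Existentially closed skew fields are studied in
\cite{HW75}. Macintyre's argument \cite{Ma72} is model-theoretic, and it shows
that a finitely generated skew field embedding in all of them has solvable word
problem. To our knowledge, the analogues of the theorems of Higman and Neumann
have remained open.

Belyaev's theorem does not settle them, for three reasons. A skew field is not
determined by the polynomial relations among its generators. A finitely presented
ring containing a given domain need not map to any skew field. Finally, a finite
system of equations that is solvable in skew fields need not have a most general
solution, and then it presents no skew field.

\subsection{This paper: overview of results and proofs}

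Our starting point is the work of Arvind and Joglekar \cite{AJ24}. They reduce
multivariate noncommutative rank to the bivariate case by means of Cohn's
embedding \cite{Co90}, which replaces the variables by $y,[y,x],[[y,x],x],\ldots$.
Ranks are preserved because $x$ enters as the variable of a skew polynomial ring.
We use the same device to compress \emph{relations} as well as variables, and
obtain the following.

\begin{itemize}
\item[1.] Every recursively presented skew field, even on countably many
  generators, embeds in a skew field defined by finitely many polynomial
  equations in two variables (Theorem~\ref{thm-main}). Conversely, finitely
  generated subfields of finitely presented skew fields are recursively
  presented.
\item[2.] A finitely generated skew field with solvable word problem lies inside
  the finitely presented \emph{algebra} itself, before any fractions are taken.
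  Hence it embeds in every existentially closed skew field
  (Theorem~\ref{thm-wp}).
\end{itemize}

The proof is a sequence of reductions.

In Section~\ref{sec-poly} we replace singular matrices by polynomial relations.
For each singular matrix $A$ we adjoin a generic factorization $A=C_1C_2$ through
a smaller dimension. The difficulty is that an enumeration of the relations gives
only upper bounds on the rank of $A$. We choose the factorization so that its
relations can be enumerated without knowing this rank.

In Section~\ref{sec-vars} we use iterated commutators to pass from countably many
generators to three, and from finitely many generators to two.

Section~\ref{sec-finite} makes the set of relations finite. A linear equation
between iterated commutators yields infinitely many others on taking further
commutators. We arrange that these consequences are the steps of a counter
machine that writes out the required relations. The algebra so presented is built
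from the given one by adjoining free variables and then skew polynomial
variables. This is what guarantees a most general solution.

\section{Preliminaries}\label{sec-prel}

Throughout, $\F$ is a field that is finitely generated over its prime field, for
instance $\mathbb{Q}$ or a finite field. Algebras are associative $\F$-algebras
with $1$, skew fields have $\F$ in their center, and homomorphisms fix $\F$. We
write $[f,g]=fg-gf$ and $\ad f=[f,\cdot\,]$. The free product of algebras over
$\F$ is denoted by $*$. Thus $R*\fa{Z}$ is obtained from $R$ by adjoining
variables that commute only with $\F$. The rank of a matrix over a skew field is
denoted by $\rk$.

\paragraph{Full Matrices and Linearization}
An $n\times n$ matrix over an algebra is \emph{full} if it is not the product of
an $n\times(n-1)$ matrix and an $(n-1)\times n$ matrix. A matrix that is not full
is singular under every homomorphism to a skew field.

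Let $B$ be a square matrix over $R*\fa{Z}$. Higman linearization \cite{Hig40}
uses elementary row and column operations to turn $B\oplus I$ into a matrix
\begin{equation}\label{eq-linear}
  L=L_0+\sum_{z\in Z}L_z\,z,\qquad L_0\text{ over }R,\quad L_z\text{ over }\F .
\end{equation}
Under a homomorphism to a skew field, $B$ is singular iff $L$ is. When $R$ is a
free algebra, $L$ is computable from $B$.

\paragraph{Universal Localization}
For a set $\Sigma$ of square matrices over $R$, the \emph{universal localization}
$R_\Sigma$ is obtained by freely adjoining inverses of these matrices. We need
the following standard results, see \cite[Chapter 7]{Co06} and \cite{Co95,Sch85}.

\begin{fact}\label{fact-loc}\hfill
\begin{enumerate}
\item Let $T$ be a universal localization of $R$, or a skew field generated by an
  image of $R$. Every element of $T$ is an entry of $A^{-1}$ for some matrix $A$
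  over $R$ that is invertible over $T$.
\item A universal localization of $R_\Sigma$ is a universal localization of $R$.
\item Suppose $R$ is a subalgebra of a skew field $D$, generates it, and every
  full matrix over $R$ is invertible over $D$. Then $D$ is the universal
  localization of $R$ at its full matrices.
\item For a skew field $D$, the algebra $D*\fa{Z}$ embeds as in part 3 in a skew
  field, which we denote by $D(Z)$.
\item Any two skew fields embed in a common skew field.
\end{enumerate}
\end{fact}

We also use a criterion of Cohn and Reutenauer \cite{CR99}. A proof of the form
we need is in the appendix.

\begin{lemma}\label{lem-criterion}
  Let $L$ be an $N\times N$ matrix as in \eqref{eq-linear}, where $R=D$ is a skew
  field. Then $L$ is singular over $D(Z)$ iff there are subspaces
  $\cY\subseteq\F^{1\times N}$ and $\cX\subseteq\F^{N\times1}$ such that
  \begin{equation}\label{eq-criterion}
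    \cY L_z\cX=0\ \text{ for all }z,\qquad
    \rk(YL_0X)<\dim\cY+\dim\cX-N .
  \end{equation}
  Here the rows of $Y$ form a basis of $\cY$ and the columns of $X$ form a basis
  of $\cX$. Moreover, if \eqref{eq-criterion} holds then $L$ is singular for all
  values of the variables in any skew field containing $D$.
\end{lemma}

\paragraph{Presentations of Skew Fields}
Let $\bar a=(a_0,a_1,\ldots)$ be a finite or countable tuple in a skew field. Its
\emph{singular kernel} $\cP(\bar a)$ is the set of square matrices $A$ over
$\fa{y_0,y_1,\ldots}$ for which $A(\bar a)$ is singular. It determines the skew
field generated by $\bar a$ up to isomorphism \cite{Co95}. Its $1\times1$ members
are the polynomial relations of $\bar a$.

\begin{definition}\label{def-pres}
  Let $\bar a$ generate the skew field $D$. A set $\Phi\subseteq\cP(\bar a)$ is a
  set of \emph{defining relations} if, for every tuple $\bar b$ in every skew
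  field,
  \[
    \Phi\subseteq\cP(\bar b)\ \text{ implies }\ \cP(\bar a)\subseteq\cP(\bar b).
  \]
  We call $D$ \emph{finitely presented} if $\bar a$ and $\Phi$ can be chosen
  finite, and \emph{recursively presented} if $\Phi$ can be chosen r.e. For
  finite $\bar a$, we say $D$ has \emph{solvable word problem} if $\cP(\bar a)$
  is decidable.
\end{definition}

In other words, $\bar a$ is the most general solution of $\Phi$, and every other
solution is a specialization of it.

\begin{lemma}\label{lem-easy}
  If $\bar a$ has an r.e.\ set of defining relations, then $\cP(\bar a)$ is r.e.
  So is $\cP(\bar b)$ for every finite tuple $\bar b$ in the skew field generated
  by $\bar a$.
\end{lemma}

\begin{proof}
  Singularity of a matrix is a first-order statement, and the theory of skew
  fields over $\F$ is recursively axiomatized. So the first assertion follows
  from the completeness theorem.

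  By Fact~\ref{fact-loc}(1) we can write $b_i=u_iA_i(\bar a)^{-1}v_i$ with
  vectors $u_i,v_i$ over $\F$. After linearization, a matrix in $\bar b$ takes
  the form $L_0+\sum_iL_ib_i=L_0-UA(\bar a)^{-1}V$. Here $U,V$ are over $\F$ and
  $A$ is a direct sum of copies of the $A_i$. This matrix is singular iff
  $\left(\begin{smallmatrix}A&V\\U&L_0\end{smallmatrix}\right)\in\cP(\bar a)$.
\end{proof}

\paragraph{Cohn's Embedding Theorem}
For a derivation $\delta$ of $R$, the skew polynomial ring $R[t;\delta]$ is
defined by $[t,r]=\delta(r)$. For an automorphism $\sigma$, the ring
$R[t^{\pm1};\sigma]$ is defined by $trt^{-1}=\sigma(r)$. Over a skew field both
are Ore domains, so they have skew fields of fractions.

Cohn's embedding \cite{Co90} rests on the isomorphism
\[
  \fa{t,u_0}\cong\fa{u_0,u_1,\ldots}[t;\delta],\qquad\delta(u_n)=u_{n+1},
\]
and on the fact that $\delta$ extends to the free skew field (see \cite{AJ24} for
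an exposition). We will repeat such steps many times, so we isolate a property
that they preserve.

\begin{definition}
  An algebra $R$ is \emph{admissible} if it is a subalgebra of a skew field
  $U(R)$ such that
  \begin{itemize}
  \item[(U1)] $U(R)$ is a universal localization of $R$, and
  \item[(U2)] a square matrix over $R$ that is singular over $U(R)$ is singular
    under every homomorphism from $R$ to a skew field.
  \end{itemize}
  An inclusion $R\subseteq R'$ of admissible algebras is an \emph{admissible
  extension} if it extends to an embedding $U(R)\subseteq U(R')$.
\end{definition}

By (U2), $U(R)$ is the universal field of fractions of $R$ in Cohn's sense.
Applying (U2) to square submatrices, we see that no homomorphism to a skew field
gives a matrix a larger rank than it has over $U(R)$. Also, defining relations of
the algebra $R$ are defining relations of the skew field $U(R)$. In particular,
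\emph{if $R$ is admissible and finitely presented, then $U(R)$ is a finitely
presented skew field}.

\begin{lemma}\label{lem-closure}
  Let $R$ be admissible. The following are admissible extensions of $R$:
  \begin{enumerate}
  \item $R*\fa{Z}$, for any set $Z$;
  \item $R[t;\delta]$ and $R[t^{\pm1};\sigma]$, for any $\F$-linear derivation
    $\delta$ or automorphism $\sigma$;
  \item the union of any chain $R\subseteq R_1\subseteq R_2\subseteq\cdots$ of
    admissible extensions.
  \end{enumerate}
\end{lemma}

We defer this proof to the appendix as well.

\section{The Reduction from singular matrices to polynomial relations}
\label{sec-poly}

An example of Cohn, recalled in \cite{AJ24}, shows why a reduction is needed. The
elements $y,xy,x^2y,x^3y$ satisfy no polynomial relation, yet they form a
singular $2\times2$ matrix. To express singularity by polynomials we must add
generators. The next lemma does this while keeping the singular kernel r.e.

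\begin{lemma}\label{lem-factor}
  Let $\bar a$ generate $D$, let $\cP(\bar a)$ be r.e., and let $A\in\cP(\bar a)$
  have size $n\ge2$. Put $m=n-1$. Over some skew field containing $D$ there are
  an $n\times m$ matrix $C_1$ and an $m\times n$ matrix $C_2$ such that
  $A(\bar a)=C_1C_2$ and $\cP(\bar a,C_1,C_2)$ is r.e. An algorithm enumerating
  $\cP(\bar a,C_1,C_2)$ can be computed from $A$ and an algorithm enumerating
  $\cP(\bar a)$.
\end{lemma}

\begin{proof}
  We write $A$ for $A(\bar a)$. Padding a rank factorization with zeros, choose
  $c\in D^{n\times m}$ and $r\in D^{m\times n}$ such that
  \[
    A=cr,\qquad\rk c=\rk r=\rk A .
  \]
  Then $c$ has the same column space as $A$, and $r$ has the same row space as
  $A$. Let $G$ be an $m\times m$ matrix of new variables, and let $Z$ be the set
  of its entries. The matrix $G$ is full, because it specializes to $I$. So over
  $D(Z)$ we can define
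  \[
    C_1=cG,\qquad C_2=G^{-1}r .
  \]
  We may be unable to compute $c$, $r$ or their rank. We will show that the
  enumeration does not need them.

  Consider a square matrix in $\bar a$ and the entries of $C_1,C_2$. After
  linearization it has the form
  \[
    B=B_0+P_1(I_k\otimes C_1)Q_1+P_2(I_k\otimes C_2)Q_2 ,
  \]
  where $B_0$ is an $N\times N$ matrix of polynomials in $\bar a$ and the
  $P_i,Q_i$ are over $\F$. Let
  \[
    L=\begin{pmatrix}
      B_0&P_2&P_1(I_k\otimes c)\\
      -(I_k\otimes G)Q_1&0&I_{km}\\
      -(I_k\otimes r)Q_2&I_k\otimes G&0
    \end{pmatrix}.
  \]
  The Schur complement of the last two block rows and columns is $B$. Hence $B$
  is singular iff $L$ is, and we apply Lemma~\ref{lem-criterion} to $L$.

  The variables $Z$ occur only in the last $2km$ rows and the first $N+km$
  columns of $L$. There they form the matrix $(I_{2k}\otimes G)Q$ with
  $Q=(-Q_1)\oplus I_{km}$. Adding one dimension to $\cX$ or $\cY$ raises the rank
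  in \eqref{eq-criterion} by at most one, so it preserves the inequality. We may
  therefore assume that $\cX=\cX_0\oplus\F^{km}$ and $\cY=\F^{N}\oplus\cY_0$,
  where
  \[
    \cY_0=\{\,w\in\F^{1\times2km}:\ w(I_{2k}\otimes J)Q\cX_0=0
      \text{ for all }J\in\F^{m\times m}\}.
  \]
  The space $\cY_0$ is closed under right multiplication by every
  $I_{2k}\otimes J$. Hence it is the row space of $(Y_1\ \ Y_2)\otimes I_m$,
  where $Y_1,Y_2\in\F^{\ell\times k}$ and $(Y_1\ \ Y_2)$ has rank $\ell$. With
  $X_0$ a basis matrix of $\cX_0$, the matrix in \eqref{eq-criterion} is
  \[
    YL_0X=\begin{pmatrix}
      (B_0\ \ P_2)X_0&P_1(I_k\otimes c)\\
      -(Y_2\otimes r)(Q_2\ \ 0)X_0&Y_1\otimes I_m
    \end{pmatrix}.
  \]

  Choose invertible $S,S'$ over $\F$ with $SY_1S'=I_j\oplus0$. Multiply the
  second block row by $S\otimes I_m$ and the second block column by
  $S'\otimes I_m$. The result has the form
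  \[
    \begin{pmatrix}
      K&P'(I_j\otimes c)&P''(I\otimes c)\\
      (I_j\otimes r)Q'&I_{jm}&0\\
      (I\otimes r)Q''&0&0
    \end{pmatrix},
  \]
  where $K=(B_0\ \ P_2)X_0$ and $P',P'',Q',Q''$ are computable matrices over
  $\F$. Eliminating the block $I_{jm}$ involves $c$ and $r$ only through $cr=A$.
  In the last block column we can then replace $c$ by $A$ without changing its
  span. Likewise we can replace $r$ by $A$ in the last block row. Thus
  $\rk(YL_0X)=jm+\rk K^\#$, where
  \[
    K^\#=\begin{pmatrix}
      K-P'(I_j\otimes A)Q'&P''(I\otimes A)\\
      (I\otimes A)Q''&0
    \end{pmatrix}.
  \]
  This is a matrix of polynomials in $\bar a$, computable from $A$, $B$ and
  $\cX_0$.

  We have shown that $B$ is singular iff some subspace
  $\cX_0\subseteq\F^{N+km}$ satisfies
  \[
    \rk K^\#<\kappa,\qquad\text{where }\kappa=\dim\cX_0+(\ell-k-j)m .
  \]
  The inequality says that $\kappa\ge1$ and that all $\kappa\times\kappa$
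  submatrices of $K^\#$ lie in $\cP(\bar a)$. As the subspaces $\cX_0$ can be
  listed, this gives the required enumeration.
\end{proof}

We call an algebra \emph{recursively presented} if it has finitely or countably
many generators and an r.e.\ set of defining polynomial relations.

\begin{theorem}\label{thm-poly}
  Every recursively presented skew field embeds in $U(R)$ for some recursively
  presented admissible algebra $R$.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem-easy} the skew field has a generating tuple $\bar a^{(0)}$
  with r.e.\ singular kernel. We extend it to tuples
  $\bar a^{(1)},\bar a^{(2)},\ldots$ as follows. At stage $s$, run the
  enumerations of $\cP(\bar a^{(0)}),\ldots,\cP(\bar a^{(s)})$ for $s$ steps each.
  Then apply Lemma~\ref{lem-factor} successively to the matrices of size at least
  $2$ that have appeared, and call the result $\bar a^{(s+1)}$.

  The kernels are uniformly r.e., so the union $\bar b$ of these tuples has r.e.\
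  singular kernel. Let $R$ be the algebra and $E$ the skew field generated by
  $\bar b$. The $1\times1$ members of $\cP(\bar b)$ give a recursive presentation
  of $R$.

  A square matrix over $R$ that is singular over $E$ is either the $1\times1$
  zero matrix or is factored at some stage. So it is not full over $R$. This
  gives (U2) with $U(R)=E$, and (U1) follows from Fact~\ref{fact-loc}(3).
\end{proof}

\section{Reductions to three and to two variables}\label{sec-vars}

In this section we adapt Cohn's embedding to generators that satisfy relations.
Such generators cannot in general be shifted by a derivation. Instead, we obtain
them as commutators of elements from two sequences that can be shifted.

\begin{theorem}\label{thm-vars}
  Let $R$ be an admissible algebra.
  \begin{enumerate}
  \item If $R$ is recursively presented, it has an admissible extension that is
    recursively presented on three generators.
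  \item If $R$ is finitely presented, it has an admissible extension that is
    finitely presented on two generators.
  \end{enumerate}
\end{theorem}

\begin{proof}
  For part 1, let $d_0,d_1,\ldots$ be the generators of $R$, padded with zeros if
  they are finite in number. On $R*\fa{u_0,u_1,\ldots}$ define derivations
  $\partial_j$, for $j\ge0$, by
  \[
    \partial_j(R)=0,\qquad\partial_j(u_n)=d_{j+n}.
  \]
  They commute, since $\partial_i\partial_j$ vanishes on the generators. Adjoin
  skew polynomial variables $s_0,s_1,\ldots$ for them, one at a time. The
  resulting algebra $R'$ is defined by the relations of $R$ together with
  \begin{equation}\label{eq-su}
    [s_i,s_j]=0,\qquad[s_j,d_n]=0,\qquad[s_j,u_n]=d_{j+n}.
  \end{equation}
  Now set
  \[
    \delta(R)=0,\qquad\delta(u_n)=u_{n+1},\qquad\delta(s_j)=-s_{j+1}.
  \]
  This respects the first two families in \eqref{eq-su}. It respects the third
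  because $-[s_{j+1},u_n]+[s_j,u_{n+1}]=0$. So $\delta$ is a derivation of $R'$,
  and $R'[t;\delta]$ is an admissible extension of $R$ by
  Lemma~\ref{lem-closure}. In it we have
  \[
    u_n=(\ad t)^nu_0,\qquad s_j=(-\ad t)^js_0,\qquad d_n=[s_0,u_n].
  \]
  Substituting these expressions gives a recursive presentation on $t,u_0,s_0$.

  For part 2, let the generators be $d_0,\ldots,d_N$ and put $d_n=0$ for $n>N$.
  Construct $R'$ as above with only $u_0,\ldots,u_N$ and $s_0,\ldots,s_N$. Define
  $\delta$ as before, except that $\delta(u_N)=s_0$ and $\delta(s_N)=0$. The only
  new cases to check are the relations $[s_j,u_n]=d_{j+n}$ with $j=N$ or $n=N$.
  For these, both $[\delta s_j,u_n]$ and $[s_j,\delta u_n]$ are zero. Hence
  $R'[t;\delta]$ is a finitely presented admissible extension of $R$. It is
  generated by $t$ and $u_0$, because $s_0=(\ad t)^{N+1}u_0$.
\end{proof}

\section{The Reduction to finitely many relations}\label{sec-finite}

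In this section we prove the following theorem.

\begin{theorem}\label{thm-finite}
  Every admissible algebra that is recursively presented on finitely many
  generators has a finitely presented admissible extension.
\end{theorem}

We first encode the relations in a finitely presented bimodule, and then realize
its left action by commutators. The simulation of counter machines in modules
goes back to work of Kharlampovich, see \cite{KS95}. What we need in addition is
that the bimodule be free on the right, apart from one summand. This freeness
allows us to apply Lemma~\ref{lem-closure}.

\subsection{Counter machines as bimodules}

Let $\cF_r=\fa{a_1,h_1}\otimes\cdots\otimes\fa{a_r,h_r}$, and let $\cA_r$ be its
quotient by the relations $a_ih_i=h_i^2=0$. A basis of $\cA_r$ is given by the
products $w_1\cdots w_r$ in which each $w_i$ is $a_i^n$ or $h_ia_i^n$ for some
$n\ge0$. We think of $h_ia_i^n$ as saying that counter $i$ holds $n$, with $h_i$
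marking the bottom of the counter.

\begin{lemma}\label{lem-machine}
  Let $\Lambda$ be a free algebra of finite rank and let $I\subseteq\Lambda^l$ be
  an r.e.\ right submodule. For some $r$ there is a finite presentation of an
  $(\cF_r,\Lambda)$-bimodule with the following properties. Its generators
  include $e_1,\ldots,e_l$, its relations include $a_ie_j=h_ie_j=0$ for all
  $i,j$, and:
  \begin{enumerate}
  \item The relations imply $\sum_je_jg_j=0$ for every $(g_1,\ldots,g_l)\in I$.
  \item Let $M$ be the $(\cA_r,\Lambda)$-bimodule with the same presentation. The
    natural map $\Lambda^l/I\to M$ is injective, and its cokernel is a free right
    $\Lambda$-module.
  \end{enumerate}
\end{lemma}

The machine and the verification of these properties are in the appendix.

\subsection{Replacing the operators by skew polynomial variables}

The algebra $\cA_r$ is not suited to our purpose as it stands. Its relations are
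not commutator relations, so they cannot be imposed directly on inner
derivations. We replace it by a finitely presented tower of skew polynomial
rings. Define
\[
  W=\F[\eta_n:n\ge0][a;\delta]\ \subseteq\
  H=\F[\eta_n:n\in\Z][a;\delta][\beta^{\pm1};\sigma],
\]
where the $\eta_n$ commute, $\delta(\eta_n)=\sigma(\eta_n)=\eta_{n+1}$ and
$\sigma(a)=a$. Put $h=\eta_0$. Thus $W$ is Cohn's ring $\fa{a,h}$ with the
iterated commutators $\eta_n=(\ad a)^nh$ made to commute. The extra variable
$\beta$ is modelled on Baumslag's construction for metabelian groups
\cite{Ba72}.

\begin{lemma}\label{lem-H}
  The algebra $H$ is generated by $a,h,\beta^{\pm1}$ with defining relations
  \[
    \beta\beta^{-1}=\beta^{-1}\beta=1,\qquad\beta a=a\beta,\qquad
    \beta h\beta^{-1}=[a,h],\qquad[h,[a,h]]=0 .
  \]
  It is free as a right $W$-module.
\end{lemma}

\begin{proof}
  The relations hold in $H$. Conversely, assume them and put
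  $\eta_n=\beta^nh\beta^{-n}$. Conjugating by $\beta^n$ gives
  $[a,\eta_n]=\eta_{n+1}$ and $[\eta_n,\eta_{n+1}]=0$ for all $n\in\Z$. The
  identity
  \[
    [a,[\eta_n,\eta_{n+j}]]=[\eta_{n+1},\eta_{n+j}]+[\eta_n,\eta_{n+j+1}]
  \]
  shows by induction on $j$ that all the $\eta_n$ commute. So all defining
  relations of the tower follow. A right $W$-basis of $H$ consists of the
  products of a power of $\beta$ and a monomial in the $\eta_n$ with $n<0$.
\end{proof}

Let $W_r$ and $H_r$ be the $r$-fold tensor powers of $W$ and $H$, with generators
$a_i,h_i,\beta_i^{\pm1}$. In $\cA_r$ we have
$(\ad a_i)^nh_i=(-1)^nh_ia_i^n$, and for fixed $i$ the product of any two such
elements is zero. Hence there are surjections $\cF_r\to W_r\to\cA_r$.

We cannot simply read the presentation of $M$ over $W_r$, since freeness might be
lost. We get around this by applying Lemma~\ref{lem-machine} a second time, to
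enforce the relations of $\cA_r$ itself.

\begin{lemma}\label{lem-bimodule}
  Let $\Lambda$ be a free algebra of finite rank and let $I$ be an r.e.\ ideal of
  $\Lambda$. For some $\rho$ there is a finitely presented
  $(H_\rho,\Lambda)$-bimodule $P$ with an element $e$ such that
  \begin{enumerate}
  \item $a_ie=h_ie=0$ and $\beta_ie=e$ for all $i$;
  \item the annihilator of $e$ in $\Lambda$ is $I$, and $P/e\Lambda$ is a free
    right $\Lambda$-module.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lem-machine} with $l=1$ to obtain $r$, $M$ and $e=e_1$. If the
  presentation has $m$ generators, then
  \[
    M=(V\otimes_\F\Lambda)/K,\qquad V=\cA_r^m,
  \]
  where $K$ is a finitely generated sub-bimodule.

  The left $W_r$-module $V$ is a right module over the opposite algebra
  $W_r^{\rm op}$. This algebra is a quotient of a free algebra $\Lambda'$ of rank
  $2r$. So $V=\Lambda'^m/I'$, and $I'$ is decidable. Apply
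  Lemma~\ref{lem-machine} to $I'$ to obtain $r'$, a finite presentation, and an
  $(\cA_{r'},\Lambda')$-bimodule $M'$. Put $\rho=r'+r$. Let $V'$ be the left
  module over $W_\rho=W_{r'}\otimes W_r$ with this finite presentation, where the
  right action of $\Lambda'$ is read as the left action of $W_r$.

  By Lemma~\ref{lem-machine}(1) there is a natural map $V\to V'$. It is
  $W_\rho$-linear if we let the generators of $W_{r'}$ act on $V$ as zero. By
  Lemma~\ref{lem-machine}(2), $V$ is a direct summand of $M'$ over $\Lambda'$.
  Hence $V$ is also a direct summand of $M'\otimes_{\Lambda'}W_r^{\rm op}$. The
  latter is a $W_\rho$-module satisfying the relations of $V'$, so the inclusion
  of $V$ factors through $V'$. Therefore $V\to V'$ is injective.

  Now $K\subseteq V\otimes\Lambda\subseteq V'\otimes\Lambda$ is a finitely
  generated $(W_\rho,\Lambda)$-sub-bimodule. So
  \[
    \widetilde M=(V'\otimes_\F\Lambda)/K
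  \]
  is a finitely presented $(W_\rho,\Lambda)$-bimodule. It contains $M$, and the
  quotient $\widetilde M/M=(V'/V)\otimes_\F\Lambda$ is free over $\Lambda$. Hence
  $e\Lambda\cong\Lambda/I$ and $\widetilde M/e\Lambda$ is free over $\Lambda$.
  All the generators $a_i,h_i$ of $W_\rho$ annihilate $e$.

  Since $H_\rho$ is a free right $W_\rho$-module, there is an exact sequence
  \[
    0\to H_\rho\otimes_{W_\rho}e\Lambda\to H_\rho\otimes_{W_\rho}\widetilde M
    \to H_\rho\otimes_{W_\rho}(\widetilde M/e\Lambda)\to0 .
  \]
  Its middle term is finitely presented, and its last term is free over
  $\Lambda$. Let $P$ be the quotient of the middle term by the $\rho$ relations
  $(\beta_i-1)\otimes e=0$. These relations lie in the first term. The left ideal
  of $H_\rho$ generated by all $a_i,h_i,\beta_i-1$ is the kernel of the character
  $a_i,h_i\mapsto0$, $\beta_i\mapsto1$. So the relations reduce the first term to
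  exactly $\Lambda/I$, and they leave the last term unchanged.
\end{proof}

\subsection{From bimodules to algebras}

Suppose an algebra $S$ contains commuting homomorphic images of $H_\rho$ and
$\Lambda$. Then $S$ is an $(H_\rho,\Lambda)$-bimodule under
\begin{equation}\label{eq-adjoint}
  a_i\cdot s=[a_i,s],\qquad h_i\cdot s=[h_i,s],\qquad
  \beta_i\cdot s=\beta_is\beta_i^{-1},
\end{equation}
with $\Lambda$ acting by right multiplication. Indeed, the relations in
Lemma~\ref{lem-H} involve only commutators and conjugation, so they pass to these
operators.

\begin{proof}[Proof of Theorem~\ref{thm-finite}]
  Write the given algebra as $R=\Lambda/I$, and take $P$ and $e$ from
  Lemma~\ref{lem-bimodule}. Define an algebra $S$ whose generators are those of
  $\Lambda$, of $H_\rho$ and of $P$, with the following relations:
  \begin{enumerate}
  \item the relations of $H_\rho$;
  \item each generator of $\Lambda$ commutes with each generator of $H_\rho$;
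  \item the relations of $P$, interpreted by \eqref{eq-adjoint};
  \item $e=1$.
  \end{enumerate}
  This is a finite presentation. We will identify $S$ with a tower to which
  Lemma~\ref{lem-closure} applies.

  By Lemma~\ref{lem-bimodule}, $\overline P=P/PI$ is a free right $R$-module with
  a basis $\{e\}\cup Z$, where $e\notin Z$. Let $T=R*\fa{Z}$. We identify
  $\overline P$ with the subspace $R\oplus\bigoplus_{z\in Z}zR$ of $T$, so that
  $e$ becomes $1$.

  The elements $a_i$ and $\eta_{i,n}$ of $H_\rho$ act on $\overline P$ by right
  $R$-linear maps that kill $1$. So each extends uniquely to a derivation of $T$
  vanishing on $R$. Similarly, each $\beta_i$ extends uniquely to an automorphism
  of $T$ fixing $R$. Derivations and automorphisms of $T$ are determined by their
  restrictions to $\overline P$. Hence these extensions satisfy the commutator
  and conjugation relations that define the tower $H_\rho$.

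  We can therefore adjoin to $T$, for $i=1,\ldots,\rho$ in turn, first the
  variables $\eta_{i,n}$ one at a time, then $a_i$, and then $\beta_i^{\pm1}$.
  Each new variable acts on $T$ as just described, and on the earlier variables
  as in $H_\rho$. Call the resulting algebra $T'$. By Lemma~\ref{lem-closure} it
  is an admissible extension of $R$.

  The action \eqref{eq-adjoint} on $T'$ restricts to the given action on
  $\overline P$. So relations 1--4 hold in $T'$, and we get a homomorphism
  $S\to T'$.

  Conversely, relations 1--3 give a bimodule map $P\to S$. Since $eI=0$ in $P$
  and $e=1$ in $S$, the ideal $I$ vanishes in $S$. Thus we get a homomorphism
  $R\to S$ and a bimodule map $\overline P\to S$ extending it. Together they
  extend to a homomorphism $T\to S$. The commutation rules between $T$ and the
  skew variables hold in $S$ on $\overline P$, and hence on all of $T$. With
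  relations 1, this gives a homomorphism $T'\to S$. The two homomorphisms are
  mutually inverse on generators, so $S\cong T'$.
\end{proof}

\section{The Embedding Theorems}

We now combine the reductions.

\begin{theorem}[Higman embedding for skew fields]\label{thm-main}
  For a finitely generated skew field $D$ over $\F$, the following are
  equivalent.
  \begin{enumerate}
  \item $D$ is recursively presented.
  \item $D$ embeds in the universal field of fractions of a domain of the form
    $\fa{x,y}/(f_1,\ldots,f_m)$.
  \item $D$ embeds in a finitely presented skew field.
  \end{enumerate}
  The implication from 1 to 2 also holds for countably generated $D$.
\end{theorem}

\begin{proof}
  Assume 1. By Theorem~\ref{thm-poly}, $D\subseteq U(R)$ for a recursively
  presented admissible algebra $R$. Apply Theorem~\ref{thm-vars}(1), then
  Theorem~\ref{thm-finite}, and then Theorem~\ref{thm-vars}(2). We obtain an
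  admissible extension $R\subseteq S$ in which $S$ is finitely presented on two
  generators. As $D\subseteq U(R)\subseteq U(S)$, this proves 2.

  In 2, the polynomials $f_1,\ldots,f_m$ are defining relations of the universal
  field of fractions, which gives 3. Finally, 3 implies 1 by
  Lemma~\ref{lem-easy}.
\end{proof}

A skew field $E$ is \emph{existentially closed} if every finite system of
polynomial equations with coefficients in $E$ that is solvable in a skew field
containing $E$ is solvable in $E$. As always, $\F$ is central in all these skew
fields.

\begin{theorem}\label{thm-wp}
  For a finitely generated skew field $D$ over $\F$, the following are
  equivalent.
  \begin{enumerate}
  \item $D$ has solvable word problem.
  \item $D$ is a subalgebra of a finitely presented two-generator domain that has
    a universal field of fractions.
  \item $D$ embeds in every existentially closed skew field.
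  \end{enumerate}
\end{theorem}

\begin{proof}
  Assume 1, and let $\bar a$ generate $D$. By Fact~\ref{fact-loc}(1), every
  element of $D$ is an entry of $A(\bar a)^{-1}$ for some square matrix
  $A\notin\cP(\bar a)$. These entries can be listed. Polynomial relations among
  them are decidable, by the reduction in the proof of Lemma~\ref{lem-easy}. So
  $D$ is recursively presented \emph{as an algebra}, and it is admissible with
  $U(D)=D$. Now Theorems~\ref{thm-vars} and~\ref{thm-finite} give 2.

  Assume 2, let $S$ be the domain, and let $E$ be existentially closed. By
  Fact~\ref{fact-loc}(5), the finitely many relations of $S$ are solvable in a
  skew field containing $E$. So there is a homomorphism $S\to E$. Its restriction
  to the skew field $D$ is injective, which gives 3.

  The implication from 3 to 1 is Macintyre's theorem \cite{Ma72}.
\end{proof}

\begin{remark}
  The proofs of 2 and 3 use only that $D$ is recursively presented as an algebra.
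  So they apply to every countable skew field with computable arithmetic and
  decidable equality, for example the field of algebraic numbers.
\end{remark}

\paragraph{Concluding Remarks.}
We have shown that the finitely generated subfields of finitely presented skew
fields are exactly the recursively presented ones, and that two variables and
polynomial relations always suffice. Two refinements are left open. First, in
Definition~\ref{def-pres} a singular matrix need only be a logical consequence of
the defining relations. We do not know whether the finitely presented algebra can
be chosen so that every singular matrix over it is in fact non-full. Second, we
do not know whether a skew field with solvable word problem always embeds in a
finitely presented skew field that again has solvable word problem.

\begin{thebibliography}{99}

\bibitem{AJ24}
V.~Arvind and P.~S. Joglekar.
\newblock A multivariate to bivariate reduction for noncommutative rank and related results.
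\newblock arXiv:2404.16382, 2024.

\bibitem{Ba72}
G.~Baumslag.
\newblock A finitely presented metabelian group with a free abelian derived group of infinite rank.
\newblock {\em Proc. Amer. Math. Soc.}, 35:61--62, 1972.

\bibitem{Bel96}
O.~V. Belegradek.
\newblock Higman's embedding theorem in a general setting and its application to existentially closed algebras.
\newblock {\em Notre Dame J. Formal Logic}, 37:613--624, 1996.

\bibitem{Be78}
V.~Ya. Belyaev.
\newblock Subrings of finitely presented associative rings.
\newblock {\em Algebra i Logika}, 17:627--638, 1978.

\bibitem{BH74}
W.~W. Boone and G.~Higman.
\newblock An algebraic characterization of groups with soluble word problem.
\newblock {\em J. Austral. Math. Soc.}, 18:41--53, 1974.

\bibitem{Co90}
P.~M. Cohn.
\newblock An embedding theorem for free associative algebras.
\newblock {\em Mathematica Pannonica}, 1(1):49--56, 1990.

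\bibitem{Co95}
P.~M. Cohn.
\newblock {\em Skew Fields: Theory of General Division Rings}.
\newblock Cambridge University Press, 1995.

\bibitem{Co06}
P.~M. Cohn.
\newblock {\em Free Ideal Rings and Localization in General Rings}.
\newblock Cambridge University Press, 2006.

\bibitem{CR99}
P.~M. Cohn and C.~Reutenauer.
\newblock On the construction of the free field.
\newblock {\em Internat. J. Algebra Comput.}, 9:307--323, 1999.

\bibitem{DV25}
H.~Derksen and J.~Vol\v{c}i\v{c}.
\newblock Invariants of finite groups acting on (free) skew fields.
\newblock arXiv:2512.03223, 2025.

\bibitem{GGOW20}
A.~Garg, L.~Gurvits, R.~Oliveira, and A.~Wigderson.
\newblock Operator scaling: Theory and applications.
\newblock {\em Found. Comput. Math.}, 20(2):223--290, 2020.

\bibitem{Hig40}
G.~Higman.
\newblock The units of group-rings.
\newblock {\em Proc. London Math. Soc.}, s2-46:231--248, 1940.

\bibitem{Hig61}
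G.~Higman.
\newblock Subgroups of finitely presented groups.
\newblock {\em Proc. Roy. Soc. London Ser. A}, 262:455--475, 1961.

\bibitem{HW75}
J.~Hirschfeld and W.~H. Wheeler.
\newblock {\em Forcing, Arithmetic, Division Rings}.
\newblock Lecture Notes in Mathematics 454. Springer, 1975.

\bibitem{IQS18}
G.~Ivanyos, Y.~Qiao, and K.~V. Subrahmanyam.
\newblock Constructive non-commutative rank computation is in deterministic polynomial time.
\newblock {\em Comput. Complex.}, 27(4):561--593, 2018.

\bibitem{JZ19}
A.~Jaikin-Zapirain.
\newblock The base change in the Atiyah and the L\"uck approximation conjectures.
\newblock {\em Geom. Funct. Anal.}, 29:464--538, 2019.

\bibitem{KS95}
O.~G. Kharlampovich and M.~V. Sapir.
\newblock Algorithmic problems in varieties.
\newblock {\em Internat. J. Algebra Comput.}, 5:379--602, 1995.

\bibitem{Ma72}
A.~Macintyre.
\newblock Omitting quantifier-free types in generic structures.
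\newblock {\em J. Symbolic Logic}, 37:512--520, 1972.

\bibitem{Ma73}
A.~Macintyre.
\newblock The word problem for division rings.
\newblock {\em J. Symbolic Logic}, 38:428--436, 1973.

\bibitem{Ma79}
A.~Macintyre.
\newblock Combinatorial problems for skew fields. I. Analogue of Britton's lemma, and results of Adjan--Rabin type.
\newblock {\em Proc. London Math. Soc. (3)}, 39:211--236, 1979.

\bibitem{MR67}
A.~R. Meyer and D.~M. Ritchie.
\newblock The complexity of loop programs.
\newblock In {\em Proc. 22nd ACM National Conference}, pages 465--469, 1967.

\bibitem{Mu67}
V.~L. Murskii.
\newblock Isomorphic embeddability of a semigroup with an enumerable set of defining relations in a finitely presented semigroup.
\newblock {\em Mat. Zametki}, 1:217--224, 1967.

\bibitem{Ne73}
B.~H. Neumann.
\newblock The isomorphism problem for algebraically closed groups.
\newblock In {\em Word Problems}, pages 553--562. North-Holland, 1973.

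\bibitem{OAI26}
OpenAI.
\newblock Polynomial hitting lists for noncommutative rational formulas.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{Sch85}
A.~H. Schofield.
\newblock {\em Representations of Rings over Skew Fields}.
\newblock Cambridge University Press, 1985.

\end{thebibliography}

\newpage

\begin{center}
  \LARGE{Appendix}
\end{center}

\section{Deferred Proofs}

\paragraph{Proof of Lemma~\ref{lem-criterion}}

\begin{proof}
  We use the following inequality over a skew field. If $K$ is a $p\times q$
  matrix, $Y$ has $p'$ independent rows and $X$ has $q'$ independent columns,
  then
  \begin{equation}\label{eq-sylv}
    \rk K\le\rk(YKX)+(p-p')+(q-q').
  \end{equation}
  If \eqref{eq-criterion} holds, then $YLX=YL_0X$ for all values of the
  variables. So \eqref{eq-sylv} gives $\rk L<N$.

  Conversely, suppose $L$ is singular over $D(Z)$. Then it is not full over
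  $T=D*\fa{Z}$. The algebra $T$ is graded by degree in $Z$, and its component
  $T_j$ is the $j$-th tensor power of $T_1$ over $D$. Write $L=PQ$, where $P$ has
  columns $p_1,\ldots,p_s$ and $s<N$. Choose this factorization with $s$ minimal,
  and then with the sum of the degrees $d_i=\deg p_i$ minimal. Let $v_i$ be the
  leading homogeneous component of $p_i$.

  We claim that the $v_i$ are right linearly independent over $T$. Otherwise
  there is a nontrivial homogeneous relation $\sum_iv_iq_i=0$. Let $q_k$ be a
  nonzero coefficient of least degree $j$. Choose a left $D$-linear map
  $\lambda:T_j\to D$ with $\lambda(q_k)=1$. It extends to a left $T$-linear map
  from $\bigoplus_{i\ge j}T_i=T\otimes_DT_j$ to $T$. Applying it to the relation
  gives $v_k+\sum_{i\ne k}v_i\lambda(q_i)=0$. So the invertible column operation
  $p_k\mapsto p_k+\sum_{i\ne k}p_i\lambda(q_i)$ lowers $d_k$ or makes $p_k$ zero.
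  This contradicts minimality and proves the claim.

  Consequently $\deg\sum_ip_iq_i=\max_i(d_i+\deg q_i)$ for all $q_i\in T$. As $L$
  has degree at most $1$, the $i$-th row of $Q$ is over $D$ whenever $d_i\ge1$.
  Let $\alpha$ be the number of indices with $d_i=0$. Over $D$, choose $Y'$ with
  $p'=N-\alpha$ independent rows annihilating these columns $p_i$. Choose $X'$
  with $q'=N-s+\alpha$ independent columns annihilated by the rows of $Q$ with
  $d_i\ge1$. Then $Y'LX'=0$ and $p'+q'>N$.

  Expand $Y'=\sum_\mu b_\mu Y_\mu$ and $X'=\sum_\nu X_\nu b_\nu$ in an
  $\F$-basis $(b_\mu)$ of $D$. The elements $b_\mu zb_\nu$ of $T_1$ are linearly
  independent over $\F$. Comparing homogeneous components, we get $Y'L_0X'=0$ and
  $Y_\mu L_zX_\nu=0$ for all $\mu,\nu,z$. Let $\cY$ be spanned by the rows of the
  $Y_\mu$, and let $\cX$ be spanned by the columns of the $X_\nu$. Then
  $Y'=Y''Y$ and $X'=XX''$, where $Y''$ has $p'$ independent rows and $X''$ has
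  $q'$ independent columns. By \eqref{eq-sylv},
  \[
    \rk(YL_0X)\le(\dim\cY-p')+(\dim\cX-q')<\dim\cY+\dim\cX-N.\qedhere
  \]
\end{proof}

\paragraph{Proof of Lemma~\ref{lem-closure}}

\begin{proof}
  Let $D=U(R)$, and let $\Sigma$ be the set of all square matrices over $R$ that
  are invertible over $D$. By (U1) we have $D=R_\Sigma$.

  \emph{Part 1.} We have $R*\fa{Z}\subseteq D*\fa{Z}=(R*\fa{Z})_\Sigma$. So
  $D(Z)$ satisfies (U1) by Fact~\ref{fact-loc}(2) and (4). For (U2) it suffices
  to consider a linear matrix $L$ as in \eqref{eq-linear} that is singular over
  $D(Z)$. Lemma~\ref{lem-criterion} gives subspaces satisfying
  \eqref{eq-criterion} over $D$. Consider a homomorphism from $R*\fa{Z}$ to a
  skew field $E$. The matrix $YL_0X$ is over $R$, so its rank over $E$ is at most
  its rank over $D$. Hence \eqref{eq-criterion} holds over $E$, and the image of
  $L$ is singular.

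  \emph{Part 2.} The homomorphism $r\mapsto r+\delta(r)\epsilon$ from $R$ to
  $D[\epsilon]/(\epsilon^2)$ inverts $\Sigma$, so it extends to $D$. Thus
  $\delta$ extends to a derivation of $D$, and
  $R[t;\delta]\subseteq D[t;\delta]$.

  In $R[t;\delta]_\Sigma$, the maps $d\mapsto[t,d]$ and $d\mapsto\delta(d)$ are
  derivations on $D$ that agree on $R$. They therefore agree on the entries of
  inverses of matrices in $\Sigma$, and so on $D$. It follows that
  $R[t;\delta]_\Sigma=D[t;\delta]$. By Fact~\ref{fact-loc}(2), the skew field of
  fractions of $D[t;\delta]$ satisfies (U1).

  For (U2) we compare ranks of truncations, as in the theory of extensions of
  rank functions \cite{JZ19}. Let $A$ be an $N\times N$ matrix over $R[t;\delta]$
  that is singular over this skew field. Clearing denominators, we have $vA=0$
  for a nonzero row $v$ over $D[t;\delta]$, say of degree less than $m$. Let
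  $A_m$ be the matrix over $R$ whose $Nm$ rows list the left coefficients of the
  rows of $A,tA,\ldots,t^{m-1}A$. Its rows are dependent over $D$.

  Let $\varphi$ be a homomorphism from $R[t;\delta]$ to a skew field $E$, and put
  $\tau=\varphi(t)$. It factors as
  \[
    R[t;\delta]\to E[t;\ad\tau]=E[t']\to E,
  \]
  where $t'=t-\tau$ is central and the last map sets $t'=0$. By (U2) for $R$, the
  rows of $A_m$ are dependent over $E$. So $wA=0$ for a nonzero row $w$ over
  $E[t']$. Divide $w$ by the highest possible power of $t'$ and set $t'=0$. This
  shows that $\varphi(A)$ is singular.

  Now let $\sigma$ be an automorphism. By (U2), $\Sigma$ is the set of matrices
  that are invertible under some homomorphism to a skew field. So $\Sigma$ is
  $\sigma$-invariant, $\sigma$ extends to $D$, and
  $R[t^{\pm1};\sigma]_\Sigma=D[t^{\pm1};\sigma]$. This gives (U1). For (U2),
  multiply $v$ on the left and $A$ on the right by powers of $t$ to remove
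  negative exponents. Then repeat the above argument with the central variable
  $t'=\tau^{-1}t$, dividing by powers of $t'-1$ and setting $t'=1$.

  \emph{Part 3.} Let $\Sigma_i$ be the set of matrices over $R_i$ that are
  invertible over $U(R_i)$. The skew field $\bigcup_iU(R_i)$ is the localization
  of $\bigcup_iR_i$ at $\bigcup_i\Sigma_i$. Property (U2) holds because every
  matrix lies over some $R_i$.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem-machine}}

\begin{proof}
  We consider programs with $r$ counters and finitely many states. Each state $q$
  carries one of the following instructions, shown with its relations.
  \begin{center}
  \begin{tabular}{lll}
    increment $i$ & add $1$ to counter $i$, go to $q'$ & $q=a_iq'$\\[3pt]
    test $i$ & if counter $i$ is positive, subtract $1$, go to $q'$ & $a_iq=q'$\\
             & otherwise go to $q''$ & $h_iq=h_iq''$\\[3pt]
    branch & go to each $q_s$, with weight $\lambda_s\in\Lambda$
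           & $q=\sum_sq_s\lambda_s$\\[3pt]
    halt $j$ & stop & $h_1\cdots h_rq=e_j$
  \end{tabular}
  \end{center}
  The sum in a branch is finite and may be empty. A configuration is a pair
  $(q,\bar n)$ with $\bar n\in\N^r$, and its \emph{successors} are as in the
  table. The program is \emph{terminating} if no configuration, reachable or not,
  starts an infinite chain of successors.

  For a terminating program we define \emph{values} in $\Lambda^l$ recursively. A
  configuration at ``halt $j$'' has the $j$-th unit vector as its value if all
  counters are zero, and has no value otherwise. A branch takes the weighted sum
  of the values of its successors, with weights on the right. Increments and
  tests take the value of their successor.

  \begin{claim}\label{clm-program}
    There is a terminating program with $r\ge2$ and a state $q_0$ such that the
    configurations $(q_0,(n,0,\ldots,0))$, $n\in\N$, have values $g^{(n)}$ that
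    span $I$ over $\F$. The state $q_0$ tests counter $1$. If that counter is
    positive, the program increments counter $2$ and returns to $q_0$.
  \end{claim}

  To prove the claim, choose finitely many scalars, including $-1$, that generate
  a subring of $\F$ with field of fractions $\F$. Let $\Omega$ consist of these
  scalars and the variables of $\Lambda$. A \emph{term} is a unit vector
  multiplied on the right by a word in $\Omega$. Every element of $I$ has a
  nonzero scalar multiple that is a sum of terms. The finite lists of terms whose
  sum lies in $I$ form a nonempty r.e.\ set. Hence this set is the range of a
  primitive recursive function $n\mapsto\ell_n$.

  Primitive recursive functions are computed by loop programs \cite{MR67}. These
  can be built from increments, by composition and by loops of the form ``while
  counter $i$ is positive, decrement it and run $B$'', where the body $B$ does
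  not alter counter $i$. A case distinction is a loop that runs zero times or
  once. Such a program terminates from any state and any counter values. Indeed,
  by induction on its structure the current pass through a loop body ends, and
  then counter $i$ bounds the number of further passes. This remains true if we
  insert branch instructions that lead to the next instruction or jump out to a
  later part of the program.

  Our program has this form and works as follows.
  \begin{enumerate}
  \item Move the input $n$ from counter $1$ to counter $2$.
  \item Loop over the terms of $\ell_n$. For each term, branch in two with
    weights $1$. One branch continues the loop, and the other jumps to Step 3
    with the index of the term. After the loop, execute an empty branch.
  \item Loop over the letters of the chosen term from right to left. For each
    letter, execute a one-way branch with that letter as its weight.
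  \item Compute the index $j$ of the unit vector in the term. Jump to a block
    that empties all counters and then executes ``halt $j$''.
  \end{enumerate}
  The value $g^{(n)}$ is the sum of the terms of $\ell_n$. This proves the claim.

  \medskip
  We can now give the presentation. Its generators are the states and
  $e_1,\ldots,e_l$. Its relations are those of the instructions, the relations
  $a_ie_j=h_ie_j=0$, and the \emph{start relation}
  \begin{equation}\label{eq-start}
    h_2\cdots h_r\,q_0=0 .
  \end{equation}

  \emph{Part 1.} Associate with a configuration the element
  $[q,\bar n]=\bigl(\prod_ih_ia_i^{n_i}\bigr)q$. Multiplying the instruction
  relations on the left shows that these elements satisfy the recursion that
  defines the values. Hence $[q_0,(n,0,\ldots,0)]=\sum_je_jg^{(n)}_j$.
  Multiplying \eqref{eq-start} by $h_1a_1^n$ shows that this element is zero.

  \emph{Part 2.} We work over $\cA_r$ and impose the relations in three steps.
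  After imposing $a_ie_j=h_ie_j=0$, we have a free right $\Lambda$-module $M_0$.
  Its basis consists of the $e_j$ and the elements $wq$, where $q$ is a state and
  $w=w_1\cdots w_r$ is a basis element of $\cA_r$. The exponents of the $a_i$ in
  $w$ attach a configuration to $wq$, whether or not the markers $h_i$ are
  present.

  Next we impose the instruction relations. The sub-bimodule they generate is
  spanned over $\Lambda$ by their left multiples by basis elements of $\cA_r$. We
  read each nonzero multiple as a rule that rewrites its left side as its right
  side. The left sides are as follows.
  \begin{itemize}
  \item For an increment or a branch: all $wq$.
  \item For the first relation of a test: the $wq$ in which $a_i$ has positive
    exponent.
  \item For the second relation of a test: the $wq$ with $w_i=h_i$. All other
    multiples of this relation are zero, because $a_ih_i=h_i^2=0$.
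  \item For a halt: only $h_1\cdots h_rq$. All other multiples vanish on both
    sides.
  \end{itemize}
  So each basis element is the left side of at most one rule. The right side of a
  rule is either some $e_j$, or a $\Lambda$-combination of basis elements
  attached to successor configurations. Since the program is terminating, the
  rewriting is well founded. It therefore defines a $\Lambda$-linear normal form
  map on $M_0$, whose kernel is spanned by the rules. Hence the quotient $M_1$ is
  free on the basis elements to which no rule applies. These include the $e_j$.

  Finally we impose \eqref{eq-start}. Its nonzero multiples by basis elements of
  $\cA_r$ are those by $a_1^n$ and by $h_1a_1^n$. Their normal forms are,
  respectively,
  \[
    h_2a_2^n\,h_3\cdots h_r\,q_0\qquad\text{and}\qquad\sum_je_jg^{(n)}_j .
  \]
  For the first of these, the initial loop moves $n$ to counter $2$, and then no
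  rule applies because $h_1$ is absent. So the first family consists of basis
  elements of $M_1$ other than the $e_j$. The second family generates the copy of
  $I$ in $\bigoplus_je_j\Lambda$. Therefore $M$ is the direct sum of
  $\Lambda^l/I$ and a free right $\Lambda$-module.
\end{proof}

\end{document}
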